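\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\g{\mathfrak{g}}
\def\s{\mathfrak{s}}
\def\n{\mathfrak{n}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\fk{\mathfrak{k}}
\def\fz{\mathfrak{z}}
\def\gl{\mathfrak{gl}}
\def\fsl{\mathfrak{sl}}
\def\fsp{\mathfrak{sp}}
\def\K{\mathcal{K}}
\def\W{\mathbf{W}}
\def\ad{\operatorname{ad}}
\def\Lie{\operatorname{Lie}}
\def\Mat{\operatorname{Mat}}

\begin{document}

\title[The second Kac--Weisfeiler conjecture]
{The second Kac--Weisfeiler conjecture for\\
non-reductive Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The second Kac--Weisfeiler conjecture predicts that a module with
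$p$-character $\chi$ has dimension divisible by $p^d$, where $2d$ is
the rank of the form $\chi([\cdot,\cdot])$. Premet proved it for
reductive groups. We prove it for every restricted subalgebra of
$\gl_N$ with $N<p$, and show that the dimension $p^d$ always occurs.
For each $N\ge p$ there is a counterexample in $\gl_N$. It follows
that Kac's extension of the conjecture to arbitrary algebraic groups
is true for any given group in almost all characteristics, and is
false for a solvable subgroup of $GL_{p+1}$ in every characteristic
$p$. Both directions rest on the $p$-th power of $e$ in a pair with
$[h,e]=e$, a quantity that also appears when Hu and Wang (\cite{HW}) descend
the Jordanian twist to a restricted enveloping algebra.
\end{abstract}

\maketitle

\section{Introduction and Definitions}

In 1971, Kac and Weisfeiler (\cite{KW}) described the simple modules
of completely solvable restricted Lie algebras and made two
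conjectures about dimensions. The second one says that the dimension
of a module with $p$-character $\chi$ is divisible by $p^d$, where
$2d$ is the dimension of the coadjoint orbit of $\chi$. Premet
(\cite{P}) proved it for reductive groups under the standard
hypotheses. Later, Premet and Topley (\cite{PT}) showed that in this
setting a module of dimension exactly $p^d$ always exists, which
answered a question of Humphreys, Kac and Premet.

The question whether the divisibility holds for the Lie algebra of an
arbitrary algebraic group goes back to Kac (\cite{K}). Premet and
Skryabin (\cite{PS}) approached general restricted Lie algebras by
deforming the reduced enveloping algebra to a commutative one. They
obtained partial results, among them a new proof of Premet's theorem.
More recently, Martin, Stewart and Topley (\cite{MST}) proved the {\it
first} conjecture, on the maximal dimension of a simple module, for
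all restricted subalgebras of $\gl_N$ when $p$ exceeds a non-explicit
bound depending on $N$. To our knowledge, the second conjecture has
remained open in this generality, even for large $p$.

Our approach has a parallel in the work of Hu and Wang (\cite{HW}). They
attach the twist of Giaquinto and Zhang (\cite{GZ}) to a pair of
elements with $[h,e]=e$, reduce it modulo $p$, and then show that it
respects the ideal defining the restricted enveloping algebra. This
last step is a calculation of $p$-th powers and depends on the
relation $e^p=0$ (Lemmas 3.2 and 3.4 of \cite{HW}). We do not need the
twisted coproduct itself. Our proof contains a similar test for
descent: alter a structure by an explicit formula, then check the
$p$-th powers on elements $e$ with $e^p=0$.

In this paper, we first remove the nilpotent ideal of a linear Lie
algebra $\g$ in stages. Each stage is either an induction or a
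twisting of the action by quadratic elements, and the test shows that
the twisting leaves the $p$-character unchanged. These operations are
modular forms of the Mackey-type induction of Dixmier and Duflo in
characteristic $0$ (\cite{Di}, \cite{Du}). The process stops at a
central extension of a reductive algebra. A nonstandard $p$-map on
that extension would shift the $p$-character and destroy the
divisibility, and the pairs $(h,e)$ show that this does not happen. We
thus match the simple $\g$-modules with those of a classical or Witt
algebra (Theorem \ref{reduction}), and deduce the conjecture together
with the existence of a module of dimension $p^d$ (Theorem
\ref{main}).

Pairs with $e^p\ne0$ give counterexamples. As a result, the conjecture
holds for all restricted subalgebras of $\gl_N$ {\it if and only if}
$N<p$ (Theorem \ref{sharp}). Kac's question has a positive answer for
almost all reductions of any given group, and a negative answer in
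each fixed characteristic (Theorem \ref{groups}).

\subsection{Reduced enveloping algebras}
Throughout, $\K$ is an algebraically closed field of characteristic
$p>0$, and all Lie algebras and modules are finite dimensional. For a
restricted Lie algebra $L$ and $\chi\in L^*$, set
$$
U_\chi(L)=U(L)/\bigl(x^p-x^{[p]}-\chi(x)^p\mid x\in L\bigr).
$$
This algebra has dimension $p^{\dim L}$. We write $\chi$ also for its
restriction to a subalgebra, and for the form it induces on a
quotient. Put
$$
B_\chi(x,y)=\chi([x,y]),\qquad
d(L,\chi)=\tfrac12\operatorname{rank}B_\chi .
$$
If $L=\Lie G$, the radical of $B_\chi$ is the Lie algebra of the
stabilizer scheme of $\chi$. Hence $2d(L,\chi)\le\dim G\cdot\chi$, with
equality when that stabilizer is smooth.

\begin{defi}
The pair $(L,\chi)$ has the {\it KW property} if every
$U_\chi(L)$-module has dimension divisible by $p^{d(L,\chi)}$. It has
the {\it exact KW property} if, in addition, some $U_\chi(L)$-module
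has dimension $p^{d(L,\chi)}$.

The {\it normalized dimension} of a $U_\chi(L)$-module $M$ is
$p^{-d(L,\chi)}\dim M$. We write $(L,\chi)\sim(L',\chi')$ if there is a
bijection between the isomorphism classes of simple modules over
$U_\chi(L)$ and over $U_{\chi'}(L')$ which preserves normalized
dimensions.
\end{defi}

Both properties can be tested on simple modules, so both are preserved
by $\sim$.

\subsection{Admissible linear Lie algebras}

\begin{defi}
A restricted subalgebra $\g\subseteq\gl(V)$ is {\it admissible} if one
of the following conditions holds:

(A) $\dim V<p$;

(B) each composition factor of the $\g$-module $V$ has dimension less
than $p-1$, and $e^p=0$ for every nilpotent $e\in\g$.
\end{defi}

Restricted subalgebras of an admissible algebra are admissible. In
both cases, the composition factors of $V$ have dimension less than
$p$, and the nilpotent elements of $\g$ satisfy $e^p=0$. For $p=2$ an
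admissible algebra has dimension at most $1$ and all our assertions
about it are trivial. So {\it we assume $p>2$ whenever admissible
algebras are discussed}.

\subsection{The simple Lie algebras involved}
A {\it classical simple} Lie algebra is the quotient of $\Lie G$ by
its center, for a simply connected simple algebraic group $G$. The
Witt algebra $\W=\W(1;\underline1)$ has the basis
$e_{-1},\dots,e_{p-2}$ with $[e_i,e_j]=(j-i)e_{i+j}$, where $e_j=0$ for
$j>p-2$. For $p=3$ it is $\fsl_2$, and we regard it as classical. The
{\it height} of $\chi\in\W^*$ is the least $r\ge-1$ such that
$\chi(e_j)=0$ for all $j\ge r$. We use three known theorems.

\begin{prop}[\cite{St}]\label{strade}
Let $p>2$, and let $\s$ be a Lie algebra without nonzero abelian ideals
having a faithful module of dimension $n<p$. Then either $\s$ is a
direct sum of classical simple Lie algebras, or $n=p-1$ and
$\s\cong\W$.
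\end{prop}

\begin{prop}[\cite{P}, \cite{PT}]\label{premet}
Let $G$ be a simply connected semisimple group such that $p$ is larger
than the Coxeter number of each simple factor. Then $(\Lie G,\chi)$ has
the exact KW property for every $\chi$.
\end{prop}

For such $p$, the Killing form of $\Lie G$ is nondegenerate and the
stabilizers are smooth. So this is a special case of the cited
results.

\begin{prop}[\cite{Ch}, see also \cite{FN}]\label{chang}
Let $p>3$, and let $\chi\in\W^*$ have height $r$ with $0\le r\le p-2$.
Then every simple $U_\chi(\W)$-module has dimension
$p^{\lfloor r/2\rfloor+1}$.
\end{prop}

\subsection{A lemma on pairs $(h,e)$}
The next lemma supplies the relation $e^p=0$ wherever we need it.

\begin{lemm}\label{pair}
Let $\g\subseteq\gl(V)$ be admissible, $h,e\in\g$ and $c\in\K^*$. If
$(\ad h-c)^j(e)=0$ for some $j$, then $e^p=0$.
\end{lemm}

\begin{proof}
Let $V'$ be a composition factor of $V$. The operator $e$ maps the
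generalized $\lambda$-eigenspace of $h$ on $V'$ into the generalized
$(\lambda+c)$-eigenspace. As $\dim V'<p$, the $p$ distinct scalars
$\lambda,\lambda+c,\dots,\lambda+(p-1)c$ are not all eigenvalues. Hence
$e$ is nilpotent on each $V'$, and therefore on $V$. Admissibility
gives $e^p=0$.
\end{proof}

\section{Reduction along the nilpotent ideal}

Let $L$ be a restricted Lie algebra and $\chi\in L^*$. For an ideal
$\fa$ of $L$, set
$$
\fa^\perp=\{x\in L\mid\chi([x,\fa])=0\}.
$$
An element $x$ lies in $\fa^\perp$ exactly when $\ad x$ maps $\fa$ into
$\fa\cap\ker\chi$. This condition is preserved by commutators and
$p$-th powers of operators on $\fa$. So $\fa^\perp$ is a restricted
subalgebra.

\subsection{Abelian ideals}

\begin{lemm}\label{kernel}
Let $\fk$ be an ideal of $L$ on which both $\chi$ and the $p$-map
vanish. Then $\fk$ annihilates every simple $U_\chi(L)$-module, and
$(L,\chi)\sim(L/\fk,\chi)$.
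\end{lemm}

\begin{proof}
Each $x\in\fk$ satisfies $x^p=0$ in $U_\chi(L)$. By Engel's theorem, a
nonzero module has nonzero $\fk$-invariants, and these form a
submodule. This proves the first claim. The second follows because
$\fk$ lies in the radical of $B_\chi$.
\end{proof}

The induction theorem below is standard (cf. \cite{SF}, Chapter 5). We
give the proof in order to keep track of normalized dimensions.

\begin{lemm}\label{abelian}
Let $\fa$ be an abelian ideal of $L$ on which the $p$-map vanishes.
Then $(L,\chi)\sim(\fa^\perp,\chi)$.
\end{lemm}

\begin{proof}
Write $L'=\fa^\perp\supseteq\fa$ and $c=\dim L/L'$. Let $R$ be the
radical of $B_\chi$. The radical of $B_\chi|_{L'}$ is $\fa+R$, which has
dimension $\dim R+c$. Hence
\begin{equation}\label{rank1}
d(L,\chi)=d(L',\chi)+c.
\end{equation}

Let $M_0$ be a simple $U_\chi(L')$-module. The ideal $\fa\cap\ker\chi$
of $L'$ acts on it as zero by Lemma \ref{kernel}, and it contains
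$[L',\fa]$. So each $a\in\fa$ acts by a scalar. Since $a^p=\chi(a)^p$,
that scalar is $\chi(a)$.

Choose $x_1,\dots,x_c$ spanning a complement of $L'$, and
$a_1,\dots,a_c\in\fa$ with $\chi([a_i,x_j])=\delta_{ij}$. Then
$$
\operatorname{Ind}M_0:=U_\chi(L)\otimes_{U_\chi(L')}M_0
=\bigoplus_{0\le\alpha_i<p}x_1^{\alpha_1}\cdots x_c^{\alpha_c}\otimes M_0 .
$$
All iterated commutators of $a_i$ with the $x_j$ lie in $\fa$ and act
on $M_0$ by scalars. Therefore, for $v\in M_0$,
\begin{equation}\label{lower}
\bigl(a_i-\chi(a_i)\bigr)\,x^\alpha\otimes v
=\alpha_i\,x^{\alpha-\epsilon_i}\otimes v
+(\text{terms of degree}<|\alpha|-1),
\end{equation}
where $\epsilon_i$ is the $i$-th unit vector. Thus these operators act
on leading terms as the partial derivatives of a truncated polynomial
ring. It follows that every nonzero submodule meets $M_0$, and that
$M_0$ is the whole $\chi$-eigenspace of $\fa$. So
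$\operatorname{Ind}M_0$ is simple and determines $M_0$.

Conversely, let $M$ be a simple $U_\chi(L)$-module. The operators
$a-\chi(a)$, $a\in\fa$, are nilpotent and commute, so their common
kernel is nonzero. It is stable under $L'$ and contains a simple
$U_\chi(L')$-module $M_0$. Then $M\cong\operatorname{Ind}M_0$.

Induction is therefore a bijection on simple modules. It multiplies
dimensions by $p^c$, and \eqref{rank1} completes the proof.
\end{proof}

\subsection{Twisting by a Heisenberg ideal}
In this subsection $p>2$. Let $(E,B)$ be a symplectic space of
dimension $2m$. Let $\mathcal A$ be the algebra generated by $E$ with
the relations
$$
uv-vu=B(u,v),\qquad u^p=0\qquad(u,v\in E).
$$
Its action by multiplications and derivations on
$\K[y_1,\dots,y_m]/(y_1^p,\dots,y_m^p)$ identifies it with
$\Mat_{p^m}(\K)$.

The maps $\sigma_u\colon v\mapsto B(u,v)u$ span $\fsp(E)\cong S^2E$.
Symmetrization gives the classical oscillator homomorphism of Lie
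algebras $q\colon\fsp(E)\to\mathcal A$, which satisfies
\begin{equation}\label{weil}
q(\sigma_u)=\tfrac12u^2,\qquad[q(\sigma),v]=\sigma(v)\quad(v\in E).
\end{equation}

\begin{lemm}\label{power}
For every $\sigma\in\fsp(E)$, one has $q(\sigma)^p=q(\sigma^p)$.
\end{lemm}

\begin{proof}
By Jacobson's formula, the map $\sigma\mapsto q(\sigma)^p-q(\sigma^p)$
is $p$-semilinear. It vanishes at each $\sigma_u$, because
$\sigma_u^2=0$ and $u^{2p}=0$. So it vanishes identically.
\end{proof}

\begin{lemm}\label{heis}
Let $\m$ be an ideal of $L$ on which the $p$-map vanishes. Suppose that
both $[\m,\m]$ and the center of $\m$ equal $\K z$, where $z$ is central
in $L$ and $\chi(z)=1$. Then $\m^\perp\ne L$ and
$(L,\chi)\sim(\m^\perp,\chi)$.
\end{lemm}

\begin{proof}
Put $E=\m\cap\ker\chi$ and $L'=\m^\perp$. The form $B=B_\chi|_E$ is
nondegenerate, and $\dim E=2m>0$. So $L=E\oplus L'$ is an orthogonal
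sum, $z\in L'$, and
\begin{equation}\label{rank2}
d(L,\chi)=d(L',\chi)+m.
\end{equation}
For $x\in L'$, the operator $\ad x$ preserves $E$. Its restriction
$\sigma(x)$ lies in $\fsp(E)$ because $z$ is central, and
$\sigma(x^{[p]})=\sigma(x)^p$.

Since $(z-1)^p=0$, the element $z$ acts as $1$ on all simple modules
over $U_\chi(L)$ and over $U_\chi(L')$. Put
$$
A=U_\chi(L)/(z-1),\qquad A'=U_\chi(L')/(z-1).
$$
The elements of $E$ satisfy in $A$ the defining relations of
$\mathcal A$. We twist the action of $L'$ by setting
\begin{equation}\label{twist}
x^\flat=x-q(\sigma(x))\in A\qquad(x\in L').
\end{equation}
By \eqref{weil}, $x^\flat$ commutes with $\mathcal A$. Hence
$x\mapsto x^\flat$ is a Lie homomorphism, and $z^\flat=1$.

It remains to check the $p$-th powers. As $x^\flat$ and $q(\sigma(x))$
commute, Lemma \ref{power} gives
$$
(x^\flat)^p-(x^{[p]})^\flat
=x^p-q(\sigma(x))^p-x^{[p]}+q(\sigma(x)^p)=\chi(x)^p .
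$$
So \eqref{twist} defines a homomorphism $\mathcal A\otimes A'\to A$. It
is surjective, and both algebras have dimension $p^{\dim L-1}$.
Therefore $A\cong\Mat_{p^m}(A')$, and the assertion follows from
\eqref{rank2}.
\end{proof}

\subsection{The reduction step}
Now let $\g\subseteq\gl(V)$ be admissible and $\chi\in\g^*$. Let
$V_1,\dots,V_t$ be the composition factors of $V$, and let $\n$ be the
kernel of the action of $\g$ on $\bigoplus V_i$. The ideal $\n$ consists
of nilpotent operators, so it is nilpotent and its $p$-map is zero.
Let $\fk$ be the largest ideal of $\g$ contained in $\n\cap\ker\chi$.
Set
\begin{equation}\label{quot}
L=\g/\fk,\qquad\m=\n/\fk .
\end{equation}
By construction, $\chi$ vanishes on no nonzero ideal of $L$ contained
in $\m$. We call $(\g,\chi)$ {\it terminal} if $\m$ is central in $L$.

\begin{prop}\label{step}
If $(\g,\chi)$ is not terminal, there is a proper restricted subalgebra
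$\g'\subset\g$ with $(\g,\chi)\sim(\g',\chi)$.
\end{prop}

\begin{proof}
We first find a proper restricted subalgebra $L'\subset L$ with
$(L,\chi)\sim(L',\chi)$.

(I) Suppose that $\m$ contains an abelian ideal $\fa$ of $L$ which is
not central in $L$. Then $[L,\fa]$ is a nonzero ideal inside $\m$, so
$\chi([L,\fa])\ne0$. By Lemma \ref{abelian}, we may take
$L'=\fa^\perp$.

(II) Suppose that every abelian ideal of $L$ inside $\m$ is central in
$L$. Then $\m$ is not abelian. The center of $\m$ is central in $L$, so
each of its subspaces is an ideal of $L$. Hence $\chi$ is injective on
it, and it equals $\K z$ with $\chi(z)=1$.

If $\m$ had nilpotency class $c\ge3$, the term $\gamma_{c-1}(\m)$ of its
lower central series would be a noncentral ideal of $L$. It would also
be abelian, since $2c-2>c$. This is excluded, so $[\m,\m]=\K z$. By
Lemma \ref{heis}, we may take $L'=\m^\perp$.

Let $\g'$ be the preimage of $L'$ in $\g$. Lemma \ref{kernel}, applied
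to $\fk$ in $\g$ and in $\g'$, gives
$(\g,\chi)\sim(L,\chi)\sim(L',\chi)\sim(\g',\chi)$.
\end{proof}

\section{The Kac--Weisfeiler property in the non-reductive case}

We first determine the terminal pairs, including their $p$-maps, and
combine the result with Section 2. We then show that the hypotheses
cannot be dropped, and pass to algebraic groups.

\subsection{Terminal pairs and their $p$-maps}
Call a restricted Lie algebra $\s$ {\it standard} if either
$\s=\Lie G$ with $G$ as in Proposition \ref{premet} (possibly trivial),
or $p>3$ and $\s=\W$. We keep the notation of subsection 2.3 and regard
$\bar\g=\g/\n$ as a restricted subalgebra of $\prod_i\gl(V_i)$.

\begin{lemm}\label{levi}
One has $\bar\g=\s\oplus\fz$, a direct sum of restricted ideals, where
$\s$ is standard and $\fz$ consists of the elements acting by a scalar
on every $V_i$. If $\s=\W$ with $p>3$, then $\dim V=p-1$ and $\n=0$.
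\end{lemm}

\begin{proof}
Since $\dim V_i<p$, we have $\gl(V_i)=\fsl(V_i)\oplus\K$. Let $\s$ be
the projection of $\bar\g$ to $\prod_i\fsl(V_i)$, and let $\s_i$ be its
projection to $\fsl(V_i)$. Each $\s_i$ acts irreducibly on $V_i$.

The trace argument in the proof of Lie's theorem is valid in dimension
less than $p$. It shows that a common eigenspace of an abelian ideal
of $\s_i$ is a submodule of $V_i$. Such an ideal therefore consists of
scalars of trace zero, and so it is zero.

Thus Proposition \ref{strade} applies to $\s_i$. If $p>3$ and
$\s_i\cong\W$ for some $i$, then $\dim V_i=p-1$. Admissibility forces
$V=V_i$, so $\n=0$ and $\s\cong\W$. Otherwise $\s$ is a subdirect
product of classical simple Lie algebras, and hence a direct sum of
such algebras.

In both cases $\s$ is perfect, so $\s=[\s,\s]=[\bar\g,\bar\g]$. This
gives $\bar\g=\s\oplus\fz$ with $\s=\bar\g\cap\prod_i\fsl(V_i)$. As
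$\operatorname{tr}(x^p)=\operatorname{tr}(x)^p$, the ideal $\s$ is
restricted. It has no center, so its $p$-map is the usual one.

Finally, let $G$ be the simply connected group attached to a classical
simple summand of $\s$. Some $V_i$ has a nontrivial restricted
composition factor for $\Lie G$. This factor comes from a simple
$G$-module with highest weight $\lambda\ne0$ (\cite{J}, II.3.15). Its
dimension is at least the size of the Weyl group orbit of $\lambda$.
The smallest nonzero orbits and the Coxeter numbers are as follows:
$$
\begin{array}{c|cccccccc}
 &A_n&B_n,C_n&D_n\ (n\ge4)&G_2&F_4&E_6&E_7&E_8\\ \hline
\text{orbit}&n{+}1&2n&2n&6&24&27&56&240\\
\text{Coxeter}&n{+}1&2n&2n{-}2&6&12&12&18&30
\end{array}
$$
So the Coxeter number is at most $\dim V_i<p$. Then $\Lie G$ is simple
and equals the given summand. Hence $\s$ is standard.
\end{proof}

\begin{prop}\label{terminal}
If $(\g,\chi)$ is terminal, the algebra $L$ of \eqref{quot} is a direct
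sum $\s\oplus Z$ of restricted ideals, with $\s$ standard and $Z$
central.
\end{prop}

\begin{proof}
If $\n=0$, this is Lemma \ref{levi}. So we may assume that
$L/\m=\s\oplus\fz$ with $\s=\Lie G$. Let $Z$ be the preimage of $\fz$ in
$L$.

(I) {\it $Z$ is central.} The $p$-map of $\fz$ is bijective. Hence each
element of $Z$ is congruent modulo $\m$ to $y^{[p]}$ for some $y\in Z$.
We have $[y,L]\subseteq\m$, and $\m$ is central. So $(\ad y)^2=0$, and
therefore $\ad(y^{[p]})=0$.

(II) {\it The extension splits.} The Killing form $\kappa$ of $\s$ is
nondegenerate. So each $2$-cocycle of $\s$ has the form
$\kappa(D\,\cdot,\cdot)$ for a derivation $D$, and each derivation is
inner. Hence $H^2(\s,\K)=0$, and $L=\s\oplus Z$ as a Lie algebra.

(III) {\it The summand $\s$ is restricted.} For $x\in\s$, let
$\omega(x)$ be the $Z$-component of $x^{[p]}$. The correction terms in
Jacobson's formula lie in $\s$, so $\omega$ is $p$-semilinear.

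Suppose that $h,e\in\s$ satisfy $[h,e]=2e$. Lift $h$ to
$\tilde h\in\g$. Generalized eigenspaces of $\ad\tilde h$ on $\g$ map
onto those on $L$, so $e$ lifts to a generalized eigenvector
$\tilde e\in\g$ with eigenvalue $2$. By Lemma \ref{pair},
$\tilde e^{\,p}=0$. Hence $\omega(e)=0$.

For a root $\alpha$, take a standard triple
$e_\alpha,h_\alpha,e_{-\alpha}$. The preceding paragraph applies to the
two pairs
$$
(h,e)=(h_\alpha,\,e_\alpha),\qquad
(h,e)=(-e_\alpha-e_{-\alpha},\ h_\alpha+e_\alpha-e_{-\alpha}).
$$
As $\alpha$ varies, these elements $e$ span $\s$. Thus $\omega=0$. The
center $Z$ is a restricted ideal as well, and the proof is complete.
\end{proof}

\begin{theorem}\label{reduction}
Let $\g\subseteq\gl(V)$ be admissible and $\chi\in\g^*$. There is a
restricted subquotient $\s\oplus Z$ of $\g$, with $\s$ standard and $Z$
abelian, to which $\chi$ descends, such that
$$
(\g,\chi)\sim(\s\oplus Z,\chi).
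$$
In particular, the simple $U_\chi(\g)$-modules have the same set of
normalized dimensions as the simple $U_\chi(\s)$-modules.
\end{theorem}

\begin{proof}
Proposition \ref{step} lowers the dimension and preserves
admissibility. After finitely many steps it gives a terminal pair.
Lemma \ref{kernel} and Proposition \ref{terminal} then give the first
assertion. For the second, note that
$U_\chi(\s\oplus Z)=U_\chi(\s)\otimes U_\chi(Z)$, that $U_\chi(Z)$ is
commutative, and that $d(\s\oplus Z,\chi)=d(\s,\chi)$.
\end{proof}

If $\g$ is solvable, then $\s=0$. In that case all simple
$U_\chi(\g)$-modules have dimension $p^{d(\g,\chi)}$.

\subsection{Divisibility and modules of minimal dimension}
One standard algebra is not covered by Proposition \ref{premet}.

\begin{lemm}\label{witt}
For $p>3$ and every $\chi\in\W^*$, the pair $(\W,\chi)$ has the exact KW
property.
\end{lemm}

\begin{proof}
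Let $r$ be the height of $\chi$. If $r=-1$, then $\chi=0$ and the claim
is trivial.

Let $0\le r\le p-2$. The $e_j$ with $j>r$ lie in the radical of
$B_\chi$. On $e_{-1},\dots,e_r$ the matrix of $B_\chi$ is
anti-triangular, with antidiagonal entries $(r-1-2i)\chi(e_{r-1})$.
Since $|r-1-2i|\le r+1<p$, such an entry vanishes only when $2i=r-1$.
So the rank is $r+2$ for even $r$ and $r+1$ for odd $r$. Thus
$d(\W,\chi)=\lfloor r/2\rfloor+1$, and Proposition \ref{chang} applies.

Let $r=p-1$, and let $\W_0$ be the span of $e_0,\dots,e_{p-2}$. On
$\W_0$ the matrix of $B_\chi$ is anti-triangular, with the nonzero
antidiagonal entries $(p-2-2i)\chi(e_{p-2})$. Hence
$$
d(\W,\chi)=d(\W_0,\chi)=(p-1)/2 .
$$
The algebra $\W$ has a faithful restricted module of dimension $p-1$,
namely $\K[x]/(x^p)$ modulo the constants. So $\W_0$ is solvable and
admissible. By Theorem \ref{reduction}, every $U_\chi(\W)$-module has
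dimension divisible by $p^{(p-1)/2}$. On the other hand, the maximal
dimension of a simple $\W$-module is a power of $p$ (\cite{Z}), and its
square is at most $p^p$. So all simple $U_\chi(\W)$-modules have
dimension $p^{(p-1)/2}$.
\end{proof}

\begin{theorem}\label{main}
Let $\g\subseteq\gl(V)$ be admissible; for instance, let $\g$ be any
restricted subalgebra of $\gl_N(\K)$ with $N<p$. Let $\chi\in\g^*$ and
$d=d(\g,\chi)$. Then

$(\text{\rm i})$ every $U_\chi(\g)$-module has dimension divisible by
$p^d$;

$(\text{\rm ii})$ there is a $U_\chi(\g)$-module of dimension $p^d$;

$(\text{\rm iii})$ $U_\chi(\g)\cong\Mat_{p^d}(Q)$ for an algebra $Q$ of
dimension $p^{\dim\g-2d}$ having a one-dimensional module.
\end{theorem}

\begin{proof}
Parts (i) and (ii) follow from Theorem \ref{reduction}, Proposition
\ref{premet} and Lemma \ref{witt}. For (iii), the projective cover of a
simple module $M$ occurs $\dim M$ times in the regular module. By (i),
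the regular module is a direct sum of $p^d$ copies of one projective
module $P$. Take $Q=\operatorname{End}(P)^{\mathrm{op}}$. The module in
(ii) corresponds to a one-dimensional $Q$-module.
\end{proof}

\subsection{Pairs with $e^p\ne0$}
In this subsection and the next, $p$ is any prime. A linear form
$\theta$ on $\g$ vanishing on $[\g,\g]$ defines a one-dimensional
module. Its $p$-character is given by
\begin{equation}\label{char}
\chi(x)^p=\theta(x)^p-\theta(x^{[p]}).
\end{equation}

\begin{lemm}\label{obstruction}
Suppose that $h,e\in\g$ satisfy $[h,e]=e$ and $e^{[p]}\notin[\g,\g]$.
Then there is $\chi\in\g^*$ with $d(\g,\chi)\ge1$ such that
$U_\chi(\g)$ has a one-dimensional module. In particular, $(\g,\chi)$
does not have the KW property.
\end{lemm}

\begin{proof}
Choose $\theta$ with $\theta([\g,\g])=0$ and $\theta(e^{[p]})=1$. Since
$e\in[\g,\g]$, formula \eqref{char} gives $\chi(e)=-1$. Hence
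$B_\chi(h,e)\ne0$.
\end{proof}

\begin{theorem}\label{sharp}
The following are equivalent:

$(\text{\rm i})$ $(\g,\chi)$ has the KW property for every restricted
subalgebra $\g\subseteq\gl_N(\K)$ and every $\chi\in\g^*$;

$(\text{\rm ii})$ $N<p$.
\end{theorem}

\begin{proof}
Theorem \ref{main} shows that (ii) implies (i). For the converse, it
suffices to treat $N=p$. On $V=\K[x]/(x^p-1)$, let $h=x\frac{d}{dx}$ and
let $e$ be multiplication by $x$. Then
$$
[h,e]=e,\qquad h^p=h,\qquad e^p=1 .
$$
So $\g=\K h\oplus\K e\oplus\K1$ is a restricted subalgebra of $\gl(V)$
with $[\g,\g]=\K e$. Lemma \ref{obstruction} applies.
\end{proof}

\subsection{Modulo $p$ reduction of algebraic groups}
We can now answer Kac's question in its original form, with the
dimension of the orbit in place of the rank of $B_\chi$.

\begin{theorem}\label{groups}
$(\text{\rm i})$ Let $G$ be a smooth affine group scheme over a
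finitely generated commutative ring $R$. There is $p_0$ with the
following property. For every homomorphism $R\to\K$ with $p>p_0$ and
every $\chi\in(\Lie G_\K)^*$, each $U_\chi(\Lie G_\K)$-module has
dimension divisible by $p^{\frac12\dim G_\K\cdot\chi}$, and some module
has exactly this dimension.

$(\text{\rm ii})$ For every prime $p$, there are a smooth connected
solvable subgroup $G\subset GL_{p+1}(\K)$ and $\chi\in(\Lie G)^*$ such
that $\dim G\cdot\chi\ge2$ and $U_\chi(\Lie G)$ has a one-dimensional
module.
\end{theorem}

\begin{proof}
(i) There is an integer $N$, independent of $\K$, such that $\Lie G_\K$
is a restricted subalgebra of $\gl_N(\K)$ (\cite{MST}, Section 3). By
Theorem \ref{main}, it suffices to show that all coadjoint stabilizers
are smooth for large $p$.

Consider the stabilizer group scheme over the vector bundle
$(\Lie G)^*$ on $\operatorname{Spec}R$. The points whose fiber has
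smaller dimension than its Lie algebra form a constructible set. By
Cartier's theorem, this set has no point of characteristic $0$. Its
image in $\operatorname{Spec}\mathbb Z$ is constructible and misses the
generic point, so it is finite. Take $p_0$ larger than $N$ and than
these primes.

(ii) Put $V=\K[x]/(x^{p+1})$. Let $G\subset GL(V)$ be the semidirect
product of the group $1+xV$, acting by multiplication, with the torus
$\mathbb G_m$, acting by rescaling $x$. Its Lie algebra $\g$ has the
basis $h=x\frac{d}{dx},\,x,\,x^2,\dots,x^p$, with $[h,x^i]=ix^i$ and
$[x^i,x^j]=0$. Hence $[\g,\g]$ is spanned by $x,\dots,x^{p-1}$. For
$e=x$ we have $[h,e]=e$ and $e^{[p]}=x^p\notin[\g,\g]$. Lemma
\ref{obstruction} gives the required $\chi$, because
$\dim G\cdot\chi\ge2d(\g,\chi)$.
\end{proof}

\begin{remark}
(i) Neither half of condition (B) can be omitted. In the example of
Theorem \ref{sharp}, every nilpotent element has $p$-th power zero, but
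$V$ is simple of dimension $p$. In the example of Theorem
\ref{groups}(ii), all composition factors are one-dimensional, but $e$
is nilpotent with $e^p\ne0$.

(ii) Both examples are elementary. They use the discrepancy
\eqref{char} between a weight and a $p$-character, which is familiar
from the theory of solvable algebras (\cite{KW}, \cite{SF}). Their role
here is to show that the bound $N<p$ is the best possible.

(iii) Theorem \ref{main} uses Premet's theorem and does not reprove it.
It makes no claim about reductive groups in bad characteristic.
\end{remark}

\end{document}
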